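\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\B{\mathcal{B}}
\newcommand\Ll{\mathcal{L}}
\newcommand\U{\mathcal{U}}
\newcommand\GG{\mathbf{G}}

\theoremstyle{plain}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[definition]{Remark}
\numberwithin{equation}{section}

\title[Local limit theorem on acylindrically hyperbolic groups]{A local limit theorem for random walks on acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the finitely supported symmetric random walks on an acylindrically hyperbolic group which satisfy the local limit theorem $p_n(e,e)\sim CR^{-n}n^{-3/2}$, where $R^{-1}$ is the spectral radius. It holds if the walk is spectrally positive recurrent, in a sense that we introduce, and otherwise $p_n(e,e)=o(R^{-n}n^{-3/2})$. The proof uses neither Ancona inequalities nor a coding of the group. As an application, we show that a mapping class group, or a right-angled Artin or Coxeter group, satisfies this local limit theorem for all non-elementary walks if and only if it contains none of $\Z^5$, $F_2\times \Z^2$ and $F_2\times F_2$.
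\end{abstract}

\maketitle

\section{Introduction}
\subsection{General setting}
Let $\mu$ be a probability measure on a finitely generated group $\Gamma$ and let $p_n(x,y)=\mu^{*n}(x^{-1}y)$ be the transition probabilities of the associated random walk. All measures in this paper are \emph{finitely supported}, \emph{symmetric} and \emph{aperiodic}, the last word meaning that $p_n(e,e)>0$ for large $n$. We call $\mu$ \emph{admissible} if its support generates $\Gamma$. We write
$$G(x,y|r)=\sum_{n\geq0}p_n(x,y)r^n$$
for the Green function and $R_\mu$ for its radius of convergence. We say that $\mu$ satisfies \emph{the $3/2$ law} if, for all $x,y$ in the group generated by its support,
\begin{equation}\label{eq:law}
p_n(x,y)\sim C_{x,y}R_\mu^{-n}n^{-3/2}\quad\text{with }C_{x,y}>0.
\end{equation}

This law was proved for free groups by Gerl and Woess \cite{GW} and Lalley \cite{Lalley}, for surface groups by Gou\"ezel and Lalley \cite{GL}, and for all non-elementary hyperbolic groups by Gou\"ezel \cite{Gouezel}. It can fail on free products \cite{Cartwright,CG}. On relatively hyperbolic groups, Dussaule proved it for spectrally non degenerate walks \cite{D2}, and obtained it up to multiplicative constants for the larger class of spectrally positive recurrent walks \cite{D1}. Dussaule, Peign\'e and Tapie found other asymptotics outside this class \cite{DPT,DPT2}, and conjectured in \cite{DPT} that \eqref{eq:law} holds throughout it.

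We study the same question in a much larger class of groups. Let $\Gamma$ act by isometries on a geodesic space $(X,d)$ with base point $o$. An element $w$ is \emph{loxodromic} if $n\mapsto w^no$ is a quasi-geodesic. It is \emph{WPD} if moreover, for every $C$, there is $n$ such that only finitely many elements of $\Gamma$ move both $o$ and $w^no$ by at most $C$. The group $\Gamma$ is \emph{acylindrically hyperbolic} if it is not virtually cyclic and has a WPD element for an action on a Gromov-hyperbolic space \cite{Osin}. Besides non-elementary relatively hyperbolic groups, examples include most mapping class groups, $\mathrm{Out}(F_n)$ for $n\geq2$, and non-cyclic right-angled Artin groups which are not direct products.

\subsection{Main results}
Let $\mu$ be admissible. As in \cite{D1}, the first two derivatives of the Green function are measured by
$$I^{(1)}(r)=\sum_{x\in\Gamma}G(e,x|r)^2,\qquad I^{(2)}(r)=\sum_{x,y\in\Gamma}G(e,x|r)G(x,y|r)G(y,e|r).$$
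The walk is \emph{convergent} if $I^{(1)}(R_\mu)$ is finite and \emph{divergent} otherwise.

An acylindrically hyperbolic group does not come with parabolic subgroups. We replace them as follows. Fix a WPD element $w$. For $K\geq0$, let $\Lambda_K$ be the set of $x\in\Gamma$ such that the closest point projections of $o$ and $xo$ to every translate of the axis $\langle w\rangle o$ are at most $K$ apart. These are the elements whose geodesic never follows a translate of the axis for long. Set
$$J_K(r)=\sum_{x,y\in\Lambda_K}G(e,x|r)G(x,y|r)G(y,e|r).$$

\begin{definition}\label{def:spr}
The measure $\mu$ is \emph{spectrally positive recurrent} if it is divergent and $J_K(R_\mu)<\infty$ for every $K$.
\end{definition}

Our main result says that this condition is necessary and sufficient for \eqref{eq:law}. In particular, it depends neither on $X$ nor on $w$.

\begin{theorem}\label{thm:main}
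Let $\Gamma$ be an acylindrically hyperbolic group and let $\mu$ be a finitely supported, symmetric, admissible and aperiodic probability measure on $\Gamma$.
\begin{enumerate}
\item If $\mu$ is spectrally positive recurrent, then for all $x,y\in\Gamma$ there is $C_{x,y}>0$ such that
$$p_n(x,y)\sim C_{x,y}R_\mu^{-n}n^{-3/2}.$$
\item Otherwise, $p_n(x,y)=o(R_\mu^{-n}n^{-3/2})$ for all $x,y\in\Gamma$.
\end{enumerate}
\end{theorem}

The key step is the following estimate, valid whether the walk is convergent or divergent. We write $f\lesssim g$ if $f\leq Cg$ for a constant $C$ independent of $r\in[1,R_\mu)$, and $f\asymp g$ if $f\lesssim g\lesssim f$.

\begin{theorem}\label{thm:triangle}
Under the assumptions of Theorem~\ref{thm:main}, for every large enough $K$,
$$I^{(2)}(r)\asymp I^{(1)}(r)^3\,J_K(r).$$
\end{theorem}

For relatively hyperbolic groups, Theorem~\ref{thm:main} implies the conjecture of \cite{DPT}. Indeed, a walk which is spectrally positive recurrent in the sense of that paper satisfies $p_n(e,e)\geq cR_\mu^{-n}n^{-3/2}$ for large $n$ by \cite[Theorem~1.4]{D1}, and this excludes the second alternative.

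\medskip

We then verify the criterion for all walks on a class of groups which are in general not relatively hyperbolic. Let $\GG$ be a hierarchically hyperbolic group \cite{BHS}. It comes with a set of \emph{domains} $U$, related by nesting and orthogonality, and with projections to hyperbolic spaces $\mathcal CU$. We call $U$ \emph{linear} if $\mathcal CU$ is quasi-isometric to $\R$ and $\mathcal CV$ is bounded for all $V$ properly nested in $U$. We call $U$ \emph{large} if $\mathcal CU$ is unbounded and $U$ is not linear.

\begin{definition}
The \emph{pseudo-dimension} of $\GG$, for the given structure, is the maximum of $l+3k$ over all families of pairwise orthogonal domains made of $l$ linear and $k$ large domains.
\end{definition}

A measure on $\GG$ is \emph{non-elementary} if its support generates a subgroup which is not virtually cyclic and contains a Morse element of $\GG$.

\begin{theorem}\label{thm:hhg}
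On a hierarchically hyperbolic group of pseudo-dimension at most $4$, every non-elementary measure satisfies the $3/2$ law.
\end{theorem}

Non-elementary hyperbolic groups have pseudo-dimension $3$, so this contains Gou\"ezel's theorem. It also applies to the short hierarchically hyperbolic groups of \cite{Mangioni}, among which are Artin groups of large and hyperbolic type. The bound $4$ is optimal, and leads to a classification.

\begin{corollary}\label{cor:class}
Let $\GG$ be a right-angled Artin group, a right-angled Coxeter group or the mapping class group of a surface of genus $g$ with $p$ punctures. Assume that $\GG$ is acylindrically hyperbolic. The following are equivalent.
\begin{enumerate}
\item Every non-elementary measure on $\GG$ satisfies the $3/2$ law.
\item No non-elementary measure on $\GG$ is convergent.
\item $\GG$ contains none of $\Z^5$, $F_2\times\Z^2$ and $F_2\times F_2$.
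\end{enumerate}
For a mapping class group, these conditions hold if and only if $3g-3+p\leq2$.
\end{corollary}

\begin{remark}
We do not determine the exact asymptotics in the second case of Theorem~\ref{thm:main}. We also do not know whether, in mapping class groups of higher complexity, the sets $\Lambda_K$ can be replaced by curve stabilizers in Definition~\ref{def:spr}.
\end{remark}

\subsection{Comparison with earlier work}
Definition~\ref{def:spr} is modelled on that of \cite{D1}, itself an analogue of the criterion of Dal'bo, Otal and Peign\'e \cite{DOP} for the finiteness of the Bowen--Margulis measure. The sets $\Lambda_K$ are essentially the barrier-free sets used by Yang \cite{Yang} in counting problems. Comparing $I^{(2)}$ with $(I^{(1)})^3$ is the strategy of \cite{GL,Gouezel}, and Theorem~\ref{thm:triangle} is the counterpart of the main estimate of \cite{D1}.

Those papers rely on Ancona inequalities at the spectral radius and on an automaton coding geodesics. Neither is available here. In place of the former, we cut trajectories along infinite \emph{walls}, built from the projections of \cite{BBF,BBFS}, and use that the Green operator is positive definite. Square-summability of the Green function along separating sets already appears in \cite{Gouezel}, as a step towards Ancona inequalities. In place of the automaton, we prune excursions into nested half-spaces. This yields a scalar implicit equation of the kind which is classical for free products \cite{Woess}.

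\subsection{Organization of the paper}
Section~\ref{sec:basics} introduces walls and barriers. Theorem~\ref{thm:triangle} is proved in Section~\ref{sec:triangle}. Section~\ref{sec:buds} turns a lower bound on $I^{(1)}$ into exact asymptotics, and Theorem~\ref{thm:main} follows in Section~\ref{sec:proof}. Section~\ref{sec:rd} derives spectral positive recurrence from a convolution inequality. In Section~\ref{sec:hhg} we establish this inequality in pseudo-dimension at most $4$ and prove Theorem~\ref{thm:hhg} and Corollary~\ref{cor:class}.

\section{Random walks on acylindrically hyperbolic groups}\label{sec:basics}

{\bf Standing assumptions.} Until the end of Section~\ref{sec:rd}, the group $\Gamma$ is not virtually cyclic and acts on a geodesic space $X$ with a WPD element $w$ whose orbit is strongly contracting. This means that balls disjoint from $\langle w\rangle o$ have uniformly bounded projections to it, which is automatic if $X$ is hyperbolic. Such a group is acylindrically hyperbolic \cite{BBF}, hence non-amenable. The measure $\mu$ is admissible. We set $|x|=d(o,xo)$ and $R=R_\mu$.

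\subsection{The Green operator}
A \emph{path} is a finite sequence in $\Gamma$ whose increments $s_1,\dots,s_n$ lie in the support of $\mu$. Its \emph{weight} is $r^n\prod\mu(s_i)$. Let $P$ be the Markov operator on $\ell^2(\Gamma)$. For $1\leq r<R$, the operator $G=(1-rP)^{-1}$ is bounded and positive definite, so $\langle f,f'\rangle_G=\langle Gf,f'\rangle$ is a scalar product. We usually omit $r$ and write $G_x=G(x,\cdot)$ and $I=I^{(1)}(r)=\|G_e\|^2$. Differentiating gives
\begin{equation}\label{eq:deriv}
\big(rG(x,y)\big)'=\langle G_x,G_y\rangle,\qquad (r^2I)'=2rI^{(2)}.
\end{equation}
By non-amenability, $G(e,e|R)<\infty$ \cite[Theorem~7.8]{Woess}. Stopping at the first visit to $y$ therefore gives
\begin{equation}\label{eq:super}
G(x,z)\gtrsim G(x,y)G(y,z).
\end{equation}
In particular, multiplying $x$ and $y$ on the right by elements of a fixed finite set changes $G(x,y)$ by a bounded factor.

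For $Y\subset\Gamma$ and $u\in Y$, let $F^Y_x(u)$ be the weight of the paths from $x$ to $u$ which meet $Y$ only at their endpoint. Then
\begin{equation}\label{eq:sweep}
F_x^Y\leq1_YG_x\quad\text{and}\quad \langle F^Y_x,G_y\rangle\leq G(x,y).
\end{equation}
The second inequality is an equality if every path from $x$ to $y$ meets $Y$.

\subsection{Projections}
Let $E$ be the maximal virtually cyclic subgroup containing $w$. It acts properly by isometries on $\R$, and we normalize this action so that $w$ acts by $t\mapsto t+1$.

\begin{proposition}[\cite{BBF,BBFS}]\label{prop:proj}
There are $\theta\geq1$ and an $E$-equivariant map $\pi:\Gamma\to\R$, with $\pi(e)=0$ and constant on every coset $xE\neq E$, which coincides with the closest point projection to the axis up to a bounded error. The functions $\pi_g(x)=\pi(g^{-1}x)$ have the following properties.
\begin{enumerate}
\item[(P1)] If $gE\neq hE$ and $|\pi_g(x)-\pi_g(h)|>\theta$, then $\pi_h(x)=\pi_h(g)$.
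\item[(P2)] Given $x,y$, only finitely many cosets $gE$ satisfy $|\pi_g(x)-\pi_g(y)|>\theta$.
\item[(P3)] If $\pi_g(x)\leq0\leq\pi_g(y)$ and $\pi_g(y)-\pi_g(x)>\theta$, then $$|x^{-1}g|+|g^{-1}y|\leq|x^{-1}y|+\theta.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Closest point projections between the translates of $Eo$ satisfy the projection axioms of \cite{BBF}, see also \cite[Section~5.3]{BBFS}. By \cite[Theorem~4.1]{BBFS}, they can be modified equivariantly, by a bounded amount, so that the following holds: if two cosets $Y,Z$ have distant projections to a third coset $Y'$, then $Y$ and $Y'$ have the \emph{same} projection to $Z$. For $x\notin E$, let $\pi(x)$ be the midpoint of the convex hull of the image in $\R$ of the modified projection of $xE$ to $E$. For $x\in E$, let $\pi(x)=x\cdot0$. This gives (P1) and (P2). Property (P3) holds because a geodesic whose endpoints have distant projections to a strongly contracting axis follows the axis between these projections.
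\end{proof}

The equality in (P1) will be used constantly. Note that $\pi_g(g)=0$, that $\pi_{gw^n}=\pi_g-n$, and that $\pi_g$ and $\pi_h$ differ by an isometry of $\R$ when $gE=hE$. In that case we argue ``on the line''. By (P1),
\begin{equation}\label{eq:either}
|\pi_g(x)-\pi_g(y)|>2\theta\ \text{ and }\ h\notin gE\quad\Longrightarrow\quad\pi_h(g)\in\{\pi_h(x),\pi_h(y)\}.
\end{equation}
From now on we use the sets
$$\Lambda_K=\{x\in\Gamma:\ |\pi_g(x)-\pi_g(e)|\leq K\text{ for all }g\in\Gamma\}.$$
Each of them is contained in one of the sets of the introduction and conversely, so our statements are unaffected. They are symmetric, satisfy $\Lambda_K\Lambda_{K'}\subset\Lambda_{K+K'}$, and exhaust $\Gamma$ by (P2). The next lemma is a free semigroup argument, as in \cite{DOP,Gouezel}.

\begin{lemma}\label{lem:sparse}
For every $K$, we have $\|1_{\Lambda_K}G_e\|\lesssim1$.
\end{lemma}

\begin{proof}
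Let $U=\{|\pi|\leq K\}$ and fix an integer $N>3K+\theta$. Let $x\in\Lambda_K\setminus E$ and $z\in xw^NU$. Then $\pi_x(z)>2K+\theta$ and $|\pi_x(e)|\leq K$, so $\pi(z)=\pi(x)$ by (P1), and $z\in U$. Suppose that also $z\in x'w^NU$ with $x'\in\Lambda_K$. Both $|\pi_x(x')|$ and $|\pi_{x'}(x)|$ are at most $2K$, so (P1) forces $x'\in xE$, and there are boundedly many such $x'$. By \eqref{eq:super},
$$\|1_UG_e\|^2\gtrsim\|1_{\Lambda_K\setminus E}G_e\|^2\,\|1_UG_e\|^2.$$
We conclude because $0<\|1_UG_e\|<\infty$ for $r<R$ and $\Lambda_K\cap E$ is finite.
\end{proof}

Fix $a_1,a_2,a_3$ in distinct cosets of $E$ and let $\theta_1=\theta+\max|\pi_{a_i}(a_j)|$. By (P1),
\begin{equation}\label{eq:three}
\text{for all }x,y,\text{ at most one index }i\text{ satisfies }|\pi_{xa_i}(y)|>\theta_1.
\end{equation}
Thus finitely many translates of the half-space $D=\{\pi\geq0\}$ cover $\Gamma$, and
\begin{equation}\label{eq:half}
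\|1_DG_e\|^2\gtrsim I.
\end{equation}

\subsection{Walls and barriers}
Choose $\kappa$ such that $\Lambda_\kappa$ contains the support of $\mu$. The \emph{wall} $W$ is the set of points of $D$ from which the walk can leave $D$ in one step. Every path between $\{\pi_g\geq0\}$ and $\{\pi_g<0\}$ meets $gW$.

Fix $L\geq10(\theta+\kappa)$. It may be taken as large as we wish, and constants may depend on it. Let $\beta$ be the maximal number of elements of $E$ sent by $\pi$ into an interval of length $2L$. We call $g$ and $h$ \emph{close} if $gE=hE$ and $|\pi_g(h)|<L$. At most $\beta$ elements are close to a given one.

\begin{lemma}\label{lem:wall}
We have $W\subset\Lambda_{\theta+\kappa}$. Given $x$ and $z$, at most $\beta$ elements $g$ satisfy both $z\in gW$ and $|\pi_g(x)|\geq L/2$. Consequently, for $A\subset\{|\pi|\geq L/2\}$,
\begin{equation}\label{eq:HS}
\sum_{x\in A}\sum_{u\in W}G(x,u)^2\leq\beta I,
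\end{equation}
and this sum is bounded independently of $r$ if $A$ lies in some $\Lambda_K$.
\end{lemma}

\begin{proof}
Let $u\in W$ and let $u'\notin D$ be a neighbour of $u$. Then $|\pi(u)|\leq\kappa$. If $h\notin E$ and $|\pi_h(u)-\pi_h(e)|>\theta+\kappa$, then (P1) gives $\pi(u)=\pi(h)=\pi(u')$, which is absurd.

Let $g$ and $h$ both satisfy the two conditions. Then $|\pi_g(h)|$ and $|\pi_h(g)|$ are at most $2(\theta+\kappa)$. If $gE\neq hE$, then (P1) gives $|\pi_h(x)|=|\pi_h(g)|<L/2$. So $g$ and $h$ are close. It follows that $(x,u)\mapsto x^{-1}u$ is at most $\beta$-to-one on $A\times W$. This proves \eqref{eq:HS} and, with Lemma~\ref{lem:sparse}, the last assertion.
\end{proof}

\begin{definition}
An element $g$ is a \emph{barrier} between $x$ and $y$ if $\pi_g(x)$ and $\pi_g(y)$ have opposite signs and absolute values at least $L$. We denote by $\B(x,y)$ the set of these barriers and by $b(x,y)$ its cardinality.
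\end{definition}

The function $b$ is finite, symmetric and left invariant. The sets $\Omega_n=\{x:b(e,x)\leq n\}$ satisfy $\Omega_n\subset\Lambda_{2L+n+1}$, and $\Lambda_K\subset\Omega_0$ for $K<2L$. In particular, $W$ and the support of $\mu$ lie in $\Omega_0$.

\begin{lemma}\label{lem:barrier}
Let $x,y,z\in\Gamma$.
\begin{enumerate}
\item If $g\in\B(x,y)$, then $\B(x,y)$ is the disjoint union of $\B(x,g)$, $\B(g,y)$ and a set of elements close to $g$ which contains $g$.
\item If $g,h\in\B(x,y)$ are not close, then $h\in\B(x,g)$ or $g\in\B(x,h)$. In particular $b(x,g)\neq b(x,h)$.
\item For $0\leq k<b(x,y)$, some $g\in\B(x,y)$ satisfies $k-\beta<b(x,g)\leq k$.
\item At most $2\beta$ elements of $\B(x,y)$ lie outside $\B(x,z)\cup\B(z,y)$. In particular $b(x,y)\leq b(x,z)+b(z,y)+2\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Use \eqref{eq:either} for elements outside $gE$, and argue on the line for those in $gE$.

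(2) Otherwise $h\in\B(g,y)$ and $g\in\B(h,y)$, so $b(h,y)<b(g,y)<b(h,y)$ by (1).

(3) An element $g\in\B(x,y)$ minimizing $b(g,y)$ has $b(g,y)=0$, so $b(x,y)-\beta\leq b(x,g)<b(x,y)$. Replace $y$ by $g$ and repeat.

(4) An exceptional element $g$ satisfies $|\pi_g(z)|<L$, so each coset contains at most $\beta$ of them. Suppose that $g_1,g_2,g_3$ are exceptional and lie in distinct cosets. By \eqref{eq:either}, $\pi_{g_i}(g_j)$ equals $\pi_{g_i}(x)$ or $\pi_{g_i}(y)$ for $i\neq j$. We say accordingly that $g_i$ sees $g_j$ at $x$ or at $y$. By (P1), $g_i$ sees $g_j$ at $x$ if and only if $g_j$ sees $g_i$ at $y$. Hence one of the three, say $g_2$, sees the other two at different points. Then $\pi_{g_2}(z)$ is more than $\theta$ away from one of them, say from $\pi_{g_2}(g_1)$. By (P1), $|\pi_{g_1}(z)|=|\pi_{g_1}(g_2)|\geq L$, a contradiction.
\end{proof}

A \emph{cut based at $g$} is the choice of one of the two functions $c=\pm\pi_g$. Two cuts $c,c'$ based at $g,g'$ \emph{face each other} if $c(g')\leq-L$ and $c'(g)\leq-L$. In this case
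\begin{equation}\label{eq:face}
c'(y)\geq0\quad\Longrightarrow\quad c(y)\leq-L.
\end{equation}
This follows from (P1) if $gE\neq g'E$, and is clear on the line otherwise.

\section{The second derivative of the Green function}\label{sec:triangle}

In this section we prove Theorem~\ref{thm:triangle}. A \emph{triangle} is a triple $(x,y,z)\in\Gamma^3$ and its \emph{weight} is $G(x,y)G(y,z)G(z,x)$. The \emph{mass} of a $\Gamma$-invariant set of triangles is the sum of the weights over its orbits. Thus $I^{(2)}$ is the mass of all triangles, and $J_K$ is the mass of those with $x^{-1}y,x^{-1}z\in\Lambda_K$.

\subsection{Legs of triangles}
The \emph{leg} of $x$ is $\Ll(x;y,z)=\B(x,y)\cap\B(x,z)$. It is disjoint from $\B(y,z)$. By Lemma~\ref{lem:barrier}(4), moving a vertex from $x$ to $x'$ changes the cardinality of each leg by at most $b(x,x')+4\beta$. We call $g\in\Ll(x;y,z)$ a \emph{last} element if $\Ll(g;y,z)$ is empty. A non-empty leg has a last element, since one can minimize $b(g,y)$.

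\begin{lemma}\label{lem:legs}
Let $(x,y,z)$ be a triangle.
\begin{enumerate}
\item At most $n+\beta$ elements $g\in\Ll(x;y,z)$ satisfy $\#\Ll(g;y,z)\leq n$.
\item If $g\in\Ll(x;y,z)$ and $h\in\Ll(y;x,z)$, then $h\in\B(g,y)$ and $g\in\B(x,h)$. If both are last elements, then $b(g,h)\leq2\beta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take such an element $g$ with $b(x,g)$ minimal. By Lemma~\ref{lem:barrier}(1), any other one is close to $g$ or belongs to $\Ll(g;y,z)$.

(2) We have $h\notin\B(x,g)$, since $\B(x,g)\subset\B(x,z)$. If $gE=hE$, then on the line $z$ lies between $g$ and $h$, at distance at least $L$ from both. So $g$ and $h$ are not close, and $h\in\B(g,y)$. Symmetrically, $g\in\B(x,h)$. Thus $\B(g,h)\subset\B(g,y)\cap\B(h,x)$. For last elements, this set meets neither $\B(g,z)$ nor $\B(z,h)$, and Lemma~\ref{lem:barrier}(4) applies.
\end{proof}

\begin{lemma}\label{lem:extend}
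There is a finite set $V$ with the following property. For every triangle $(x_1,x_2,x_3)$ there are $g_i,x_i'\in x_iV$, with $x_i'=g_iw^{N_i}$ and $N_i\geq L$, such that $g_i$ lies in the leg of $x_i'$ in the triangle $(x_1',x_2',x_3')$.
\end{lemma}

\begin{proof}
We modify the vertices in the order $i=1,2,3$. By \eqref{eq:three}, there is $a\in\{a_1,a_2,a_3\}$ such that $|\pi_{x_ia}|\leq\theta_1$ at the current positions of the other two vertices. Set $g_i=x_iaw^{N_i}$ and $x'_i=g_iw^{N_i}$. Then $\pi_{g_i}\leq\theta_1-N_i$ at the other two vertices. Later modifications change these values by an amount bounded in terms of the $N_j$ with $j>i$. It suffices to fix $N_3$, then $N_2$, then $N_1$ large enough.
\end{proof}

\subsection{The lower bound}
\begin{proposition}\label{prop:lower}
For every $K$, we have $I^{(2)}\gtrsim I^3J_K$.
\end{proposition}

\begin{proof}
Take $L>K$. Let $(x_1,x_2,x_3)$ be a triangle counted by $J_K$, so that $b(x_i,x_j)=0$, and apply Lemma~\ref{lem:extend}. The numbers $b(g_i,g_j)$ are bounded, and the cuts $\pi_{g_i}$ face each other by Lemma~\ref{lem:legs}(2). Choose any $y_i\in x_i'D$. By \eqref{eq:face}, $g_i$ lies in the leg of $y_i$ in $(y_1,y_2,y_3)$.

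We have $g_2\in\B(g_1,y_2)$. The set $\B(g_2,y_2)$ lies in the leg of $y_2$, so it does not meet $\B(g_1,y_3)\subset\B(y_1,y_3)$. Hence $\#\Ll(g_1;y_2,y_3)\leq b(g_1,g_2)+\beta$, and similarly for $g_2$ and $g_3$. By Lemma~\ref{lem:legs}(1), the triangle $(y_i)$ determines $(g_i)$, and therefore $(x_i)$, up to boundedly many choices. By \eqref{eq:super}, its weight is at least a constant times the weight of $(x_i)$ times $\prod_iG(x_i',y_i)^2$. We sum over the $y_i$ and use \eqref{eq:half}.
\end{proof}

\subsection{The upper bound}
With Ancona inequalities, one would remove the three legs of a triangle at a cost $I$ each. Without them we can remove one leg, provided that the rest of the triangle enters through a squared norm. We will do this twice, with a Cauchy--Schwarz inequality in between.

For a cut $c$ based at $h$, write $F^c_y=F_y^{hW}$ and define
$$Q_cf=\sum_{y:\,c(y)\geq L}\langle F^c_y,f\rangle F_y^c.$$
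By \eqref{eq:sweep}, both $\|F_y^c\|^2$ and $\|F_y^c\|_G^2$ are at most $\|1_{hW}G_y\|^2$. So \eqref{eq:HS} gives
\begin{equation}\label{eq:Qc}
\max\big(\|Q_cf\|,\|Q_cf\|_G\big)\leq\beta I\,\|1_{hW}f\|.
\end{equation}

Let $\sigma=\pm\pi$ be one of the two cuts based at $e$. Let $\mathcal F$ be the set of cuts which face $\sigma$ and are based in $\Omega_{2\beta}$. Such a cut is determined by its base. Set
$$Q=\sum_{c\in\mathcal F}Q_c,\qquad A=\Omega_{n_0}\cap\{\sigma\leq-L/2\},$$
where $n_0\geq4\beta$ will be fixed in Lemma~\ref{lem:expand}. By Lemma~\ref{lem:wall}, the walls of the cuts of $\mathcal F$ lie in $A$ and cover each point at most $\beta$ times. So $Q$ is bounded and $Q=Q1_A$. For $B\in\{Q,1_A\}$, define
$$S(B)=\sum_\sigma\sum_{x:\,\sigma(x)\geq L}\|BG_x\|_G^2,\qquad S_0(B)=\sum_\sigma\sum_{u\in W}\|BG_u\|_G^2.$$
If $\sigma(x)\geq L$, every path from $x$ to $A$ meets $W$, so $1_AG_x=\sum_{u\in W}F_x^W(u)1_AG_u$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:wall} then give
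\begin{equation}\label{eq:remove}
S(B)\leq\beta I\,S_0(B)
\end{equation}
and, in the same way,
\begin{equation}\label{eq:diag}
\sum_{u\in W}\|1_AG_u\|^2\lesssim1,\qquad\sum_{x:\,\sigma(x)\geq L}\|1_AG_x\|^2\lesssim I.
\end{equation}

Put $n_1=\beta(2\beta+3)$, and let $Z$ be the mass of the triangles whose first vertex has a leg of cardinality at most $n_1+4\beta$.

\begin{lemma}\label{lem:expand}
We have $I^{(2)}\lesssim S(Q)$ and, if $n_0$ is large enough, $Z^2\lesssim S(1_A)S(Q)$.
\end{lemma}

\begin{proof}
The modification of Lemma~\ref{lem:extend} is boundedly-to-one and changes weights by a bounded factor. So we may restrict to triangles $(y,x,z)$ with three non-empty legs. In the case of $Z$, the leg of $y$ then has cardinality at most some $n_2$ which does not depend on $n_0$.

Let $g,h,h'$ be last elements of the legs of $x,y,z$, and translate so that $g=e$. Let $\sigma,c,c'$ be the cuts based at $e,h,h'$ which are positive at $x,y,z$ respectively. By Lemma~\ref{lem:legs}(2), they face each other and $c,c'\in\mathcal F$. In particular $c'<0$ on $hW$. The equality case of \eqref{eq:sweep} gives
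$$G(x,y)=\langle F_y^c,G_x\rangle,\qquad G(x,z)=\langle F^{c'}_z,G_x\rangle,\qquad G(y,z)=\langle F_y^c,F_z^{c'}\rangle_G.$$
The weight of the triangle is therefore one of the terms obtained by expanding $\|QG_x\|_G^2$. All these terms are non-negative, which proves the first inequality.

In the case of $Z$, we have $b(h,y)\leq n_2$, so $y\in A$ if $n_0=n_2+4\beta$. Since also $G(y,z)=\langle\delta_y,F_z^{c'}\rangle_G$, the weight is a term in the expansion of $\langle1_AG_x,QG_x\rangle_G$. The Cauchy--Schwarz inequality for $\langle\cdot,\cdot\rangle_G$ gives the second inequality.
\end{proof}

\begin{lemma}\label{lem:contract}
If $K$ is large enough, then
$$S(Q)\lesssim I^{(2)}+I^3,\qquad S_0(Q)\lesssim Z+I^2,\qquad S_0(1_A)\lesssim J_K.$$
\end{lemma}

\begin{proof}
Let $\mathcal P$ be the set of pairs $(y,z)$ with $\sigma(y),\sigma(z)\leq-L$ and $\#\Ll(e;y,z)\leq n_1$. We claim that, uniformly in $p\in\Gamma$,
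\begin{equation}\label{eq:claim}
\|QG_p\|_G^2\lesssim\sum_{(y,z)\in\mathcal P}G(p,y)G(y,z)G(z,p)+I^2\|1_AG_p\|^2.
\end{equation}
By the triangle inequality, we may replace $\mathcal F$ by the subfamily of cuts whose base $h$ has a given value $k\leq2\beta$ of $b(e,h)$. Expand the squared norm as a sum over pairs of cuts $c,c'$, based at $h,h'$. By \eqref{eq:Qc}, the pairs with close bases contribute at most
$$\beta\sum_c\|Q_cG_p\|_G^2\lesssim I^2\|1_AG_p\|^2.$$
For the other pairs, \eqref{eq:sweep} gives
$$\langle Q_cG_p,Q_{c'}G_p\rangle_G\leq\sum_{c(y)\geq L,\ c'(z)\geq L}G(p,y)G(y,z)G(z,p).$$
Here $h\in\B(e,y)$ and $h'\in\B(e,z)$, so by Lemma~\ref{lem:barrier}(2) a given $(y,z)$ occurs for at most $\beta^2$ pairs of cuts. Let us check that $(y,z)\in\mathcal P$. The condition on $\sigma$ is \eqref{eq:face}. If $\#\Ll(e;y,z)>n_1$, this leg contains an element $m$ with $b(e,m)>2\beta$ which is close to neither $h$ nor $h'$. By Lemma~\ref{lem:barrier}(2), both $h$ and $h'$ lie in $\B(e,m)$. As $b(e,h)=b(e,h')$, they are close, a contradiction. This proves \eqref{eq:claim}.

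Sum \eqref{eq:claim} over the $p$ with $\sigma(p)\geq L$. Then $e\in\Ll(p;y,z)$, so each orbit of triangles occurs boundedly many times by Lemma~\ref{lem:legs}(1). With \eqref{eq:diag}, this gives the first estimate.

Now sum \eqref{eq:claim} over $p\in W$. Then $\#\Ll(p;y,z)\leq n_1+4\beta$, and each orbit occurs boundedly many times by Lemma~\ref{lem:wall}. With \eqref{eq:diag}, this gives the second estimate.

Finally, $S_0(1_A)$ is the sum of the weights of the triangles in $W\times A\times A$. Each orbit again occurs boundedly many times, and $W^{-1}A\subset\Lambda_K$ for large $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:triangle}]
The lower bound is Proposition~\ref{prop:lower}. Combining \eqref{eq:remove} with Lemmas~\ref{lem:expand} and~\ref{lem:contract}, we get
$$I^{(2)}\lesssim I\,(Z+I^2)\qquad\text{and}\qquad Z^2\lesssim IJ_K\,\big(I^{(2)}+I^3\big).$$
Hence $Y=I^{(2)}+I^3$ satisfies $Y\lesssim(I^3J_KY)^{1/2}+I^3$. Since $Y$ is finite for $r<R$ and $J_K\geq1$, it follows that $Y\lesssim I^3J_K$.
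\end{proof}

\section{Asymptotics of the Green function}\label{sec:buds}

Fix $a\notin E$ and an integer $N>|\pi(a)|+|\pi(a^{-1})|+2\theta$. Set
$$s=aw^N,\qquad v_+=w^N,\qquad v_-=w^{-N}s.$$
These elements do not depend on $\mu$. In this section \emph{we assume that they belong to the support of $\mu$}, and we prove the following.

\begin{proposition}\label{prop:exact}
If $I\gtrsim(R-r)^{-1/2}$, then for every $x$ there is $C_x>0$ such that $G'(e,x|r)\sim C_x(R-r)^{-1/2}$ as $r\nearrow R$.
\end{proposition}

\subsection{Nested half-spaces}
By the choice of $N$ and (P1),
\begin{equation}\label{eq:s}
\pi(z)\geq-|\pi(a)|\quad\Longrightarrow\quad\pi_a(sz)-\pi_a(e)>2\theta\ \text{ and }\ \pi(sz)=\pi(a).
\end{equation}
In particular $\pi>\theta$ on $v_+D$ and $\pi<-\theta$ on $v_-D$. Let $\omega=w^{-N}$. Define $v(x)=v_+$ if $\pi_x(\omega)\leq0$ and $v(x)=v_-$ otherwise, and let $D_x=xv(x)D$. Note that $x\notin D_x$.

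\begin{lemma}\label{lem:nested}
If $y\in D$, then $\pi\geq\pi(y)$ on $D_y$. If $y\in D_x$, then $D_y\subset D_x$.
\end{lemma}

\begin{proof}
We claim that if $\pi_g(\omega)<-\theta$ and $\pi_g(y)\geq0$, then $\pi_g\geq\pi_g(y)$ on $D_y$. Let $z\in D_y$, so that $|\pi_y(z)|>\theta$ and $\pi_y(z)\pi_y(\omega)\leq0$. If $yE=gE$, the claim is clear on the line. Otherwise (P1) gives first $\pi_y(\omega)=\pi_y(g)$, and then $\pi_g(z)=\pi_g(y)$.

The claim applies to $g=e$. It remains to see that it applies to $g=xv(x)$. If $v(x)=v_+$, then $\pi_g(\omega)\leq-N$. Otherwise $x'=xw^{-N}$ satisfies $\pi_{x'}(\omega)>N$. Then $\pi_{x'a}(\omega)=\pi(a^{-1})$ by (P1), and $\pi_g(\omega)=\pi(a^{-1})-N<-\theta$.
\end{proof}

Let $G^D$ be the Green function of the paths staying in $D$, and let $T(r)=G^D(e,e|r)$.

\begin{lemma}\label{lem:T}
We have $(rT)'\gtrsim I$.
\end{lemma}

\begin{proof}
As in \eqref{eq:deriv}, $(rT)'=\|G_e^D\|^2$. By \eqref{eq:s} and induction, for all $j\geq1$ we have $\pi(s^j)=\pi(a)$ and $2\theta<\pi_a(s^j)-\pi_a(e)\leq2N$. So $s$ has infinite order. For $h\notin aE$, \eqref{eq:either} shows that $\pi_h(s)=\pi_h(a)$ equals $\pi_h(e)$ or $\pi_h(s^j)$. By induction, all the $s^j$ lie in $\Lambda_K$ as soon as $K\geq2N$ and $s\in\Lambda_K$.

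Choose $k$ with $kN\geq L+|\pi(a)|$. The points $y_j=v_+^ks^j$ lie in $H=\{\pi\geq L\}$ and in a common set $\Lambda_{K'}$, and are joined to $e$ by paths in $D$. By Lemma~\ref{lem:wall}, $\sum_j\|1_WG_{y_j}\|^2$ is finite at $r=R$. So $\|1_WG_{y_j}\|\to0$, uniformly in $r$.

A path which starts at $y\in H$ and leaves $D$ meets $W$. Hence, by \eqref{eq:HS},
$$\|1_H(G_y-G^D_y)\|\leq\sum_{u\in W}G(y,u)\|1_HG_u\|\leq\|1_WG_y\|\sqrt{\beta I}.$$
On the other hand $D_y\subset H$, so $\|1_HG_y\|^2\gtrsim I$ by \eqref{eq:half}, uniformly in $y\in H$. For a fixed large $j$, we obtain $\|G_e^D\|^2\gtrsim\|G^D_{y_j}\|^2\gtrsim I$.
\end{proof}

\subsection{An implicit equation}
A \emph{bud} at $x$ is a path which steps from $x$ to $xv(x)$, makes a possibly trivial loop in $D_x$, and steps back to $x$. The buds at $x$ have total weight $r^2\mu(v(x))^2T(r)$. They are first return loops and $G(e,e|R)<\infty$, so this weight is less than $1$, even for $r=R$.

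\begin{lemma}\label{lem:core}
Every path is obtained in a unique way from a path without buds, its \emph{core}, by inserting at each time a finite, possibly empty, sequence of buds. A path stays in $D$ if and only if its core does.
\end{lemma}

\begin{proof}
Suppose that a path has buds at $x$ and $x'$ during the time intervals $[i,j]$ and $[i',j']$, with $i\leq i'<j$. If $i=i'$, the intervals coincide, since both end at the first return to $x$. If $i<i'$, then $x'\in D_x$. By Lemma~\ref{lem:nested} the path stays in $D_x$ during $[i',j']$, so $j'<j$. Thus distinct buds have disjoint interiors, or one lies in the interior of the other.

A bud at $x$ stays in $D_y$ if and only if $x\in D_y$. Therefore, deleting a bud induces a bijection between the buds not contained in it and the buds of the shorter path. It follows that deleting the maximal buds leaves a path without buds. Conversely, buds inserted into a path without buds are exactly the maximal buds of the result. The last assertion holds because $D_x\subset D$ for $x\in D$.
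\end{proof}

To a path $\gamma=(\gamma_0,\dots,\gamma_n)$ without buds, associate the series
$$\varphi(r,u)=r^n\prod_{j=1}^n\mu(\gamma_{j-1}^{-1}\gamma_j)\prod_{j=0}^n\frac1{1-r^2\mu(v(\gamma_j))^2u}.$$
Let $\Phi$ be the sum of these series over loops at $e$ in $D$, and $\Psi$ their sum over paths from $e$ to $x$. Both have non-negative coefficients, and Lemma~\ref{lem:core} gives
\begin{equation}\label{eq:implicit}
T(r)=\Phi(r,T(r)),\qquad G(e,x|r)=\Psi(r,T(r)).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:exact}]
Partial derivatives are taken term by term and evaluated at $(r,T(r))$. They are then power series in $r$ with non-negative coefficients, hence increase with $r$. Since the denominators in $\varphi$ are bounded away from $0$, we have $\varphi_r\asymp\varphi_u\asymp(n+1)\varphi$ and $\varphi_{ur}\asymp\varphi_{uu}\asymp(n+1)^2\varphi$, uniformly in $\gamma$. Therefore
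$$\Phi_r\asymp\Phi_u,\qquad\Psi_r\asymp\Psi_u,\qquad\Phi_{ur}\asymp\Phi_{uu}.$$
Put $q=1-\Phi_u$. Differentiating \eqref{eq:implicit} gives $qT'=\Phi_r$. So $q>0$, and $\Phi_r$ increases to a finite limit $\alpha_1>0$. By Lemma~\ref{lem:T}, $T'\gtrsim I\gtrsim(R-r)^{-1/2}$ near $R$, whence $q\lesssim(R-r)^{1/2}$. Moreover $-q'=\Phi_{ur}+\Phi_{uu}T'$, so
$$q(r)\geq\Phi_{uu}\int_r^RT'\gtrsim\Phi_{uu}\,(R-r)^{1/2}.$$
Hence $\Phi_{uu}$ increases to a finite limit $\alpha_2>0$, and $\Phi_{ur}$ is bounded. Now
$$-(q^2)'=2q\Phi_{ur}+2\Phi_{uu}\Phi_r\longrightarrow2\alpha_1\alpha_2.$$
Thus $q^2\sim2\alpha_1\alpha_2(R-r)$ and $T'\sim(\alpha_1/2\alpha_2)^{1/2}(R-r)^{-1/2}$.

Finally, $\Psi_r+\Psi_uT'=G'(e,x|r)\leq I\lesssim T'$ by \eqref{eq:deriv}. So $\Psi_u$ has a finite positive limit and $\Psi_r$ is bounded, which concludes the proof.
\end{proof}

\section{Proof of the local limit theorem}\label{sec:proof}

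We use the Tauberian theorem \cite[Theorem~9.1]{GL}: if a symmetric, admissible and aperiodic walk on a countable group satisfies $G'(x,y|r)\sim C_{x,y}(R-r)^{-1/2}$ with $C_{x,y}>0$ for all $x,y$, then it satisfies the $3/2$ law.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a large $K$. By \eqref{eq:deriv} and Theorem~\ref{thm:triangle}, the derivative of $-(r^2I)^{-2}$ is comparable to $J_K$. If $\mu$ is divergent, integrating gives
\begin{equation}\label{eq:integrate}
I^{(1)}(r)^{-2}\asymp\int_r^RJ_K(t)\,dt.
\end{equation}

Assume that $\mu$ is spectrally positive recurrent, so that $I\asymp(R-r)^{-1/2}$. For every large $m$, the measure $\mu^{*m}$ is admissible and its support contains $e$, $s$ and $v_\pm$. The radius of convergence of its Green function is $R^m$. Since
$$(1-rP)^{-1}=\big(1+rP+\dots+(rP)^{m-1}\big)(1-r^mP^m)^{-1},$$
the measure $\mu^{*m}$ satisfies the hypothesis of Proposition~\ref{prop:exact}, and therefore the $3/2$ law. Writing $p_{km+j}(x,y)=\sum_zp_j(x,z)p_{km}(z,y)$, we see that $n^{3/2}R^np_n(x,y)$ has a positive limit along each residue class modulo $m$. The same holds modulo $m+1$. Each class modulo $m$ meets each class modulo $m+1$ in an infinite set, so all these limits are equal.

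Assume now that $\mu$ is not spectrally positive recurrent. Then either $I$ is bounded, or \eqref{eq:integrate} holds with $J_K(t)\to\infty$ for some large $K$. In both cases $I=o((R-r)^{-1/2})$. We have $I=\sum_k(k+1)r^kp_k(e,e)$, and $R^{2k}p_{2k}(e,e)$ is non-increasing by the spectral theorem. Taking $r=R(1-1/n)$ gives $n^2R^{2n}p_{2n}(e,e)=o(n^{1/2})$. We conclude with the inequality $p_n(x,y)\leq p_{2\lfloor n/2\rfloor}(e,e)$.
\end{proof}

\section{Rapid decay and spectral positive recurrence}\label{sec:rd}

Let $\|f\|_{\mathrm{op}}$ denote the norm of convolution by $f$ on $\ell^2(\Gamma)$. In this section we assume the following form of the rapid decay property: there is $C$ such that
\begin{equation}\label{eq:RD}
\|f\|_{\mathrm{op}}\leq C\ell^2\|f\|\quad\text{for all $\ell\geq1$ and all $f$ supported in }\{|x|\leq\ell\}.
\end{equation}

\begin{proposition}\label{prop:rd}
Under \eqref{eq:RD}, the measure $\mu$ is spectrally positive recurrent.
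\end{proposition}

We start with a decay estimate in the style of Agmon \cite{Agmon}.

\begin{lemma}\label{lem:agmon}
Let $e\in\Omega\subset\Omega'\subset\Gamma$, and let $\psi:\Gamma\to[0,\infty)$ coincide with $|\cdot|$ on $\Omega$. Suppose that the increments of $\psi$ along steps of the walk are bounded, and vanish unless both endpoints lie in $\Omega'$. Set $M=\|1_\Omega G_e\|_{\mathrm{op}}$. If $\|1_{\Omega'}G_e\|\lesssim1$ and $\|1_{\Omega'}G1_{\Omega'}\|\lesssim M$, then $M\lesssim1$.
\end{lemma}

\begin{proof}
The last hypothesis means that $\|1_{\Omega'}f\|^2\lesssim M\langle(1-rP)f,f\rangle$ for all $f\in\ell^2(\Gamma)$. Let $t_r(\ell)=\|1_{\Omega'\cap\{\psi\geq\ell\}}G_e\|$. Take $f=\chi G_e$ with $\chi=\min(1,(\psi/\ell-2)_+)$. Since $(1-rP)G_e=\delta_e$ and $\chi(e)=0$,
$$\langle(1-rP)f,f\rangle=\frac r2\sum_{x,y}p_1(x,y)G_e(x)G_e(y)\big(\chi(x)-\chi(y)\big)^2.$$
For large $\ell$, only points of $\Omega'\cap\{\psi\geq\ell\}$ contribute, so $t_r(3\ell)^2\lesssim M\ell^{-2}t_r(\ell)^2$. As $M\geq1$, there is an integer $j_0=j_0(r)$ with $9^{j_0}\asymp M$ such that $t_r(3^{j+1})\leq t_r(3^j)/18$ for $j\geq j_0$. Applying \eqref{eq:RD} on the sets $\Omega\cap\{3^j\leq|x|<3^{j+1}\}$, we get
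$$M\lesssim1+\sum_{j\geq0}9^jt_r(3^j)\lesssim1+\sum_{j\leq j_0}9^jt_R(3^j).$$
Now $t_R(\ell)\to0$ as $\ell\to\infty$. If $M$ were unbounded, the right-hand side would be $o(9^{j_0})=o(M)$, which is absurd.
\end{proof}

Let $M_n=\|1_{\Omega_n}G_e\|_{\mathrm{op}}$. This is the norm of the kernel $G^{[n]}(x,y)=G(x,y)1_{b(x,y)\leq n}$.

\begin{lemma}\label{lem:Mn}
For every $n$, we have $M_n\lesssim M_{6\beta}$.
\end{lemma}

\begin{proof}
Let $Y_g=\{x:g\in\B(x,e),\ b(x,g)\leq n\}$ and $B=1+\sum_g1_{gW}G1_{Y_g}$. By Lemma~\ref{lem:wall}, the summands have uniformly bounded Hilbert--Schmidt norm, and the walls $gW$ with $Y_g\neq\emptyset$ have bounded overlap. So do the sets $Y_g$, by Lemma~\ref{lem:barrier}(2). Hence $\|B\|\lesssim1$, and it suffices to show that $G^{[n]}\leq B^*G^{[6\beta]}B$ entrywise.

Suppose that $b(x,y)\leq n$. Choose $g\in\{x\}\cup\Ll(x;y,e)$ minimizing $b(g,y)$, and then $h\in\{y\}\cup\Ll(y;g,e)$ minimizing $b(g,h)$. By minimality, $\B(g,h)$ meets neither $\B(g,e)$ nor $\B(e,h)$, so $b(g,h)\leq2\beta$. Every path from $x$ to $y$ visits a point $z\in gW$ and afterwards a point $z'\in hW$, where we take instead $z=x$ if $g=x$, and $z'=y$ if $h=y$. Since $b(z,z')\leq6\beta$, cutting the path at $z$ and $z'$ gives the inequality.
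\end{proof}

\begin{lemma}\label{lem:psi}
A function $\psi$ as in Lemma~\ref{lem:agmon} exists for $\Omega=\Omega_{6\beta}$ and $\Omega'=\Omega_{14\beta}$.
\end{lemma}

\begin{proof}
The function $\psi_0(z)=\sup_{x\in\Omega}\frac12(|x|+|z|-|x^{-1}z|)$ has bounded increments and equals $|\cdot|$ on $\Omega$. Let $Y$ be a path component of $\Gamma\setminus\Omega_{12\beta}$ and let $z_0\in Y$. Choose $g\in\B(e,z_0)$ with $9\beta<b(e,g)\leq10\beta$, and let $c$ be the cut based at $g$ which is positive at $z_0$. Since $gW\subset\Omega_{12\beta}$ does not meet $Y$, we have $c\geq0$ on $Y$.

Let $x\in\Omega$. By Lemma~\ref{lem:barrier}(4), there is $h\in\B(e,g)\cap\B(x,g)$. If $h\notin gE$, then (P1) gives $c(x)=c(h)=c(e)\leq-L$. If $h\in gE$, the inequality $c(x)\leq-L$ is clear on the line. By (P3), $|x^{-1}z|$ is within $\theta$ of $|x^{-1}g|+|g^{-1}z|$ for all $x\in\Omega$ and $z\in Y$. Hence $|\psi_0-\psi_0(g)|\leq\theta$ on $Y$. We define $\psi=\psi_0$ on $\Omega_{12\beta}$ and $\psi=\psi_0(g)$ on each component $Y$.
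\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rd}]
If $\mu$ were convergent, Lemma~\ref{lem:agmon} with $\Omega=\Omega'=\Gamma$ would show that $\|G\|=R/(R-r)$ is bounded. So $\mu$ is divergent.

Given $K$, take $L>K$. Lemma~\ref{lem:agmon} applies to $\Omega=\Omega_{6\beta}$ and $\Omega'=\Omega_{14\beta}$, by Lemmas~\ref{lem:sparse} and~\ref{lem:psi} and because $\|1_{\Omega'}G1_{\Omega'}\|\leq M_{30\beta}\lesssim M_{6\beta}$. Since $\Lambda_K\subset\Omega'$, we obtain
$$J_K\leq\|1_{\Omega'}G1_{\Omega'}\|\,\|1_{\Omega'}G_e\|^2\lesssim1.\qedhere$$
\end{proof}

\section{Hierarchically hyperbolic groups}\label{sec:hhg}

Let $\GG$ be a hierarchically hyperbolic group with word metric $d$. Such groups are known to satisfy the rapid decay property with some exponent \cite{BHS}. To obtain the exponent $2$, we add weights to the centroid method of \cite{CR,BM}.

\begin{proposition}\label{prop:hhg}
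If $\GG$ has pseudo-dimension at most $4$, then it satisfies \eqref{eq:RD} for the word length.
\end{proposition}

\subsection{Background}
We write $d_U$ for the distance between projections to $\mathcal CU$, $U\sqsubset V$ for proper nesting and $U\pitchfork V$ for transversality. In the last two cases, $U$ determines a bounded set $\rho^U_V\subset\mathcal CV$. As usual, we treat uniformly bounded sets as points. We use the following facts from \cite{BHS}, where $\delta$ is a large constant.
\begin{enumerate}
\item[(H1)] (Uniqueness and Theorem 4.5.) A subset of $\GG$ whose projections have diameter at most $C$ has cardinality bounded in terms of $C$. The sum of those $d_U(x,y)$ which exceed $\delta$ is $O(1+d(x,y))$.
\item[(H2)] (Consistency and bounded geodesic image.) If $U\pitchfork V$, every $x$ satisfies $d_U(x,\rho^V_U)\leq\delta$ or $d_V(x,\rho^U_V)\leq\delta$. If $U\pitchfork V$ or $U\sqsubset V$, and if $d_U(x,y)>\delta$, then geodesics $[x,y]$ in $\mathcal CV$ pass within $\delta$ of $\rho^U_V$.
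\item[(H3)] (Theorem 7.3.) Call \emph{hull} of $x,y$ the set of points which project within $\delta$ of a geodesic $[x,y]$ in every $\mathcal CU$. Any three points have a \emph{median}, that is, a point lying in the hull of each pair.
\item[(H4)] (Theorem 4.4.) Any $x,y$ are joined inside their hull by a sequence $(\gamma_t)$ of $O(1+d(x,y))$ points with bounded steps, whose projections backtrack by at most $\delta$.
\item[(H5)] (Lemma 2.5.) For every $C$ there is $C'$ such that, among any $C'$ domains with $d_U(x,y)\geq\delta$, one is properly nested in a domain $V$ with $d_V(x,y)\geq C$.
\item[(H6)] (Proposition 2.8.) A family of pairwise non-nested domains with $d_U(x,y)$ large enough is partially ordered by setting $U\prec V$ when $U\pitchfork V$ and $d_U(y,\rho^V_U)\leq\delta$. Incomparable domains are orthogonal.
\end{enumerate}
There are finitely many orbits of domains. So the bounded spaces $\mathcal CU$ are uniformly bounded, and there is $\delta_1\geq1$ such that, in every linear domain, a median is within $\delta_1$ of one of the three points. Fix $\tau$ much larger than $\delta$ and $\delta_1$.

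\subsection{Weighted medians}
A \emph{mark} of the triple $(x,y,z)$ is a pair $(m,\U)$, where $m$ is a median and $\U$ is the set of linear domains in which the three points are pairwise at least $\tau$ apart. A mark of $(x,y)$ is a mark of $(x,y,z)$ for some $z$. Its \emph{weight} is
$$\omega_{x,y}(m,\U)=\prod_{U\in\U}\phi\big(d_U(x,m),d_U(y,m)\big),$$
where $\phi(p,q)=(p+q)^{1/3}$ if $\min(p,q)\leq\delta_1$ and $\phi(p,q)=(pq)^{-1/3}$ otherwise. Pairs which are not marks of $(x,y)$ get weight $0$. In each $U\in\U$, exactly one of $x,y,z$ is within $\delta_1$ of $m$. So every mark of $(x,y,z)$ satisfies
\begin{equation}\label{eq:product}
\omega_{x,y}(m,\U)\,\omega_{y,z}(m,\U)\,\omega_{z,x}(m,\U)\geq1.
\end{equation}

\begin{lemma}\label{lem:marks}
Assume that the pseudo-dimension is at most $4$. If $\ell\geq1$ and $d(x,y)\leq\ell$, the marks of $(x,y)$ have total weight $O(\ell^{4/3})$.
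\end{lemma}

\begin{proof}
All bounds are uniform in $x,y$. Let $\hat d$ be the supremum of $d_V$ over the non-linear domains $V$, and write $\ell_U=d_U(x,y)$.

\emph{Step 1. Every point $m$ of the hull is at bounded $\hat d$-distance from some $\gamma_t$.} Set $f_V(t)=d_V(x,\gamma_t)-d_V(x,m)$, so that $|f_V(t)|=d_V(\gamma_t,m)+O(\delta)$. If $C$ is large enough, we cannot have $f_U(t)>C$ and $f_V(t)<-C$ for two large domains $U,V$. Indeed, they are not orthogonal. Exchanging the roles of $m$ and $\gamma_t$ if necessary, we may assume that $U\pitchfork V$ or $U\sqsubset V$. By (H2), the geodesics $[x,\gamma_t]$ and $[m,y]$ of $\mathcal CV$ would both pass near $\rho^U_V$, although they are far apart. The first $t$ such that $f_V(t)\geq-C$ for all large $V$ is therefore suitable.

\emph{Step 2. Position among the linear domains.} Let $\mathcal R$ be the set of linear domains with $\ell_U\geq\tau$. By (H6) and Dilworth's theorem, it is a union of at most four chains. For each chain $U_1\prec\dots\prec U_p$ and each point $m$, let $i(m)$ be the largest $i$ with $d_{U_i}(x,m)\geq\tau/2$, or $0$ if there is none. By (H2), $d_{U_j}(m,y)=O(\delta)$ for $j<i(m)$. With (H5) and (H4) respectively, this gives:
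\begin{enumerate}
\item[(a)] a bound on $\hat d(m,m')$ implies a bound on $|i(m)-i(m')|$;
\item[(b)] $i(\gamma_{t'})\geq i(\gamma_t)-1$ whenever $t'\geq t$.
\end{enumerate}

\emph{Step 3. Local count.} Let $(m,\U)$ be a mark of $(x,y,z)$. Then $\U\subset\mathcal R$. Two domains of $\U$ cannot be transverse, since one of the three points would violate (H2). So they are orthogonal, and $\#\U\leq4$. Applying (H2) to the three sides, we see that
\begin{equation}\label{eq:rho}
d_V(m,\rho^U_V)=O(\delta)\quad\text{if }U\in\U\text{ and }U\pitchfork V\text{ or }U\sqsubset V.
\end{equation}
In particular $i(m)\in\{j-1,j\}$ if $U_j\in\U$. In a linear domain outside $\U$, the point $m$ is within $\tau+O(\delta)$ of $x$ or of $y$.

Consider the marks with $m$ in a given set of bounded $\hat d$-diameter. By (a), there are boundedly many possibilities for the indices $i(m)$, hence for $\U$. Up to a bounded error, there are also boundedly many possibilities for the projections of $m$ to the domains outside $\U$. By (H1), $m$ is then determined, up to boundedly many choices, by the integer parts of $d_U(x,m)$ for $U\in\U$. Summing $\phi$ over these integers gives:
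\begin{enumerate}
\item[(c)] these marks involve boundedly many sets $\U$, and those with a given $\U$ have total weight $O\big(\prod_{U\in\U}\ell_U^{1/3}\big)$.
\end{enumerate}

\emph{Step 4. Global count.} By Step~1 and (c), the marks with $\#\U\leq1$ have total weight $O(\ell\cdot\ell^{1/3})$.

Call two distinct domains $U,U'$ \emph{linked} if they occur in a common mark. A large domain cannot be orthogonal to both, so by \eqref{eq:rho} the marks containing both lie in a set of bounded $\hat d$-diameter. Assign each mark with $\#\U\geq2$ to its two domains with the largest $\ell_U$. By (c) and since $\#\U\leq4$, these marks have total weight
$$O\Big(\ell^{1/3}\sum_{U,U'\text{ linked}}\min(\ell_U,\ell_{U'})\Big).$$
We claim that every $\mathcal R'\subset\mathcal R$ contains $O(\#\mathcal R')$ linked pairs. Applying this to $\mathcal R'=\{U\in\mathcal R:\ell_U\geq\lambda\}$ and integrating in $\lambda$ bounds the last sum by $O(\sum_{\mathcal R}\ell_U)=O(\ell)$, which finishes the proof.

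To prove the claim, associate with $U_j$ the smallest interval containing all $t$ such that $|i(\gamma_t)-j|\leq C$. If $C$ is large enough, Step~1 and (a) show that linked domains have intersecting intervals. By (b), $|i(\gamma_t)-j|\leq C+1$ on the whole interval, so each $t$ lies in boundedly many intervals. Of two intersecting intervals, one contains the left endpoint of the other, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:hhg}]
Let $f_1,f_2,f_3\geq0$ be supported in the ball of radius $\ell$. Consider the kernels $k_i^\U(x,y)=f_i(x^{-1}y)\,\omega_{x,y}(e,\U)^{1/2}$. By invariance and Lemma~\ref{lem:marks}, their Hilbert--Schmidt norms satisfy
$$\sum_\U\|k_i^\U\|_{\mathrm{HS}}^2=\sum_gf_i(g)^2\sum_{m,\U}\omega_{e,g}(m,\U)\leq C\ell^{4/3}\|f_i\|^2.$$
Every triple can be translated so that $e$ is a median. Using \eqref{eq:product},
$$f_1*f_2*f_3(e)\leq\sum_\U\mathrm{Tr}\big(k_1^\U k_2^\U k_3^\U\big)\leq\sum_\U\prod_i\|k_i^\U\|_{\mathrm{HS}}\leq C\ell^2\prod_i\|f_i\|.$$
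Applying this with $2\ell$ in place of $\ell$ gives $\|f_1*f_2\|\leq C\ell^2\|f_1\|\|f_2\|$. If $f\geq0$ is symmetric and supported in the ball of radius $\ell$, iterating yields
$$\|f\|_{\mathrm{op}}=\lim_{j\to\infty}\|f^{*2^j}\|^{2^{-j}}\leq\|f\|\prod_{j\geq0}(C4^j\ell^2)^{2^{-j-1}}=4C\ell^2\|f\|.$$
A general $f$ is dominated by the symmetric function $x\mapsto|f(x)|+|f(x^{-1})|$.
\end{proof}

\subsection{Proof of the classification}

\begin{proof}[Proof of Theorem~\ref{thm:hhg}]
The group $\GG$ acts properly and coboundedly on an injective metric space $X$ \cite{HHP}, and Morse subsets of $X$ are strongly contracting \cite{SZ}. The subgroup $\Gamma$ generated by the support of $\mu$ contains a Morse element, which is WPD since the action is proper. So $\Gamma$ satisfies the standing assumptions, under which Theorem~\ref{thm:main} was proved. It inherits \eqref{eq:RD} from $\GG$ by Proposition~\ref{prop:hhg}. We conclude with Proposition~\ref{prop:rd} and Theorem~\ref{thm:main}.
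\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
The $3/2$ law implies divergence, so (1) implies (2).

Suppose that $\GG$ contains a subgroup $H$ isomorphic to one of the three groups in (3). By \cite{Osin}, $\GG$ has a non-elementary acylindrical action on a hyperbolic space. Let $w$ be a loxodromic element for this action. It is WPD, and it is Morse by \cite{Sisto}. Every element of $H$ has a centralizer containing $\Z^2$, so is not loxodromic. Hence $H$ has bounded orbits \cite[Theorem~1.1]{Osin}, and $H\cap E$ is trivial because $H$ is torsion-free. Choose $K$ with $|\pi|\leq K$ on $H$, and $N>2K+\theta$. By (P1), non-trivial elements of $H$ map $\{|\pi|>K+\theta\}$ into $\{|\pi|\leq K\}$. Non-trivial powers of $w^N$ map the second set into the first. So $\langle H,w^N\rangle=H*\Z$.

The product $\mu_1$ of lazy simple random walks on the factors of $H$ has local limit exponent $5/2$ or $3$, so it is convergent. If $\mu_2$ is the simple random walk on $\Z$, then $(1-t)\mu_1+t\mu_2$ is convergent on $H*\Z$ for small $t>0$. This is Cartwright's phenomenon, see \cite[Sections~9 and~17]{Woess} or \cite{CG}. This measure is non-elementary, so (2) implies (3).

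By Theorem~\ref{thm:hhg}, it remains to see that (3) forces the standard hierarchical structure to have pseudo-dimension at most $4$. For right-angled groups, the domains are parallelism classes of cosets of standard subgroups, orthogonal domains correspond to subgraphs forming a join, and a domain whose subgraph splits as a join is bounded \cite{BR}. The standard subgroup of an unbounded domain is therefore $\Z$ or the infinite dihedral group, and then the domain is linear, or else it contains $F_2$. Thus $l$ linear and $k$ large pairwise orthogonal domains give a subgroup $\Z^l\times F_2^k$. If $l+3k\geq5$, it contains one of the three groups in (3).

For mapping class groups, the linear domains are the annuli, the large domains are the connected subsurfaces of positive complexity, and orthogonality is disjointness \cite{BHS}. If $3g-3+p\leq2$, an orthogonal family has at most two such domains and at most one large domain, so the pseudo-dimension is at most $4$. If $3g-3+p\geq3$, remove one curve from a pants decomposition. A free group supported on the resulting subsurface of complexity one and the twists about two of the remaining curves generate $F_2\times\Z^2$.
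\end{proof}

\end{document}
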